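\documentclass{amsart}
\usepackage{amssymb}

\def\cdh{\mathrm{cdh}}
\def\red{\mathrm{red}}
\def\oo{\otimes}
\def\Spec{\operatorname{Spec}}
\def\Sym{\operatorname{Sym}}
\def\Fil{\operatorname{Fil}}
\def\Kos{\operatorname{Kos}}
\def\fib{\operatorname{fib}}
\def\mult{\operatorname{mult}}
\def\on{\ \mathrm{on}\ }
\def\cO{\mathcal O}
\def\cI{\mathcal I}
\def\cK{\mathcal K}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cR{\mathcal R}
\def\fm{\mathfrak m}
\def\fn{\mathfrak n}
\def\fq{\mathfrak q}
\def\fM{\mathfrak M}
\newcommand{\bbL}{\mathbb L}
\newcommand{\bbT}{\mathbb T}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{variant}[equation]{Variant}
\theoremstyle{definition}
\newtheorem{hyp}[equation]{Hypothesis}
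\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem*{notation}{Notation}

\begin{document}

\title{$K$-theory of line bundles and regular schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a noetherian scheme and $\bbL$ the line bundle of an ample
invertible sheaf on $X$. We show that if $X$ and $\bbL$ have the same
$K$-groups in degrees $\le n$, then $X$ is regular in codimension $<n$.
We assume nothing about the characteristic, the residue fields or
excellence. The affine case proves Vorst's conjecture for all
commutative noetherian rings.
\end{abstract}

\maketitle

\section*{}

The $K$-theory of a regular noetherian scheme $X$ agrees with that of
every line bundle over $X$. Haesemeyer and Weibel \cite[Thm.\,0.1]{HW}
proved a converse for quasi-projective schemes over a field of
characteristic~0, using a single ample line bundle. We extend their
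theorem, with the same range of degrees, to all noetherian schemes.

\begin{thm}\label{main}
Let $X$ be a noetherian scheme, $\cL$ an ample invertible sheaf on $X$,
and $\bbL=\Spec(\Sym\cL)$. If $K_i(X)\to K_i(\bbL)$ is an isomorphism
for all $i\le n$, then $X$ is regular in codimension $<n$.

In particular, if $\dim X=d$, then $X$ is regular exactly when this map
is an isomorphism for all $i\le d+1$.
\end{thm}

Taking $X$ affine and $\cL$ trivial, we obtain:

\begin{cor}\label{Vorst}
Let $R$ be any commutative noetherian ring. If $K_i(R)\to K_i(R[t])$ is
an isomorphism for all $i\le n$, then $R$ is regular in codimension
$<n$.
\end{cor}

Since $K_n$-regularity implies $K_{n-1}$-regularity \cite[2.1]{Vorst},
it follows that a $K_{d+1}$-regular noetherian ring of dimension $d$ is
regular. Vorst \cite{Vorst} conjectured this for algebras essentially of
finite type over a field, and proved it for $d\le1$. Corti\~nas,
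Haesemeyer and Weibel \cite{CHW} proved the conjecture in
characteristic~0. Geisser and Hesselholt \cite{GH} treated perfect
ground fields, assuming resolution of singularities.

The closest earlier results are those of Kerz, Strunk and Tamme
\cite{KST}. They treat excellent $\Q$-algebras; excellent
$\mathbb F_p$-algebras, with $d$ increased by the $p$-ranks of the
residue fields; and excellent rings of dimension $\le1$ whose residue
fields at maximal ideals are perfect of odd characteristic. Their
Question~D asks whether the statement holds for all excellent rings.
Corollary~\ref{Vorst} answers this affirmatively.

The examples in \cite[\S4]{HW} show that ampleness cannot be omitted
from Theorem~\ref{main}. For curves, the node shows that $d+1$ cannot be
replaced by $d$. In higher dimension a shorter range is known to suffice
for affine local complete intersections in characteristic~0
\cite{HW2,Shen}. We do not determine the shortest range in general.

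As in \cite{CHW,CHWW}, we turn the hypothesis into a comparison between
Hochschild homology and its $cdh$ sheafification. This is done in
Sections~\ref{sec:loc} and~\ref{sec:cdh}. In Section~\ref{sec:fil} we
prove a Brian\c con--Skoda theorem for Hochschild homology. It rests on
the exactness of a Koszul complex on a blow-up, a classical device which
is applied to the structure sheaf in \cite{MMRS,Park}. For a singular
local ring satisfying the hypothesis, we deduce an upper bound on the
multiplicity in Section~\ref{sec:upper} and a lower bound in
Section~\ref{sec:lower}. The bounds are incompatible except in three
small cases, which are settled in Section~\ref{sec:proof}.
Section~\ref{sec:var} contains two variants.

\begin{notation}
Rings are commutative, $K$ is non-connective $K$-theory, and $NE(S)$ is
the fiber of $E(S[t])\to E(S)$. A spectrum or complex is
\emph{$n$-connected} if its $\pi_i$ vanishes for $i\le n$. Tensor
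products of complexes are derived. Hochschild homology $HH$ is derived,
and is taken over $\Z$ unless a base is shown. For an $R$-algebra $A$ we
put $HH(R,A)=HH(R)\oo_RA$. We use the same symbol for a differential
form and for its image under the ring map $\Omega^*_R\to HH_*(R)$. The
Koszul complex on a sequence $x$ is $\Kos(x)$.
\end{notation}

\section{Localization for line bundles}\label{sec:loc}

For an invertible sheaf $\cL$ on a noetherian scheme $X$, let
$N_i(X,\cL)$ be the kernel of the restriction $K_i(\bbL)\to K_i(X)$ to
the zero section. Thus $K_i(\bbL)=K_i(X)\oplus N_i(X,\cL)$. The next
proof combines a transfer with Vorst's localization argument for $NK$
\cite[\S1]{Vorst}.

\begin{prop}\label{localize}
Let $s\in H^0(X,\cL^a)$ with $a\ge1$, and let $U=X_s$. If
$N_i(X,\cL)=0$, then $N_i(U,\cL|_U)=0$.
\end{prop}

\begin{proof}
The map $f:\bbL\to\Spec(\Sym\cL^m)$ is finite locally free and respects
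zero sections. By the projection formula, $f_*f^*$ is multiplication by
$u=\sum_{j=0}^{m-1}[\cL^j]\in K_0(X)$. Hence $u$ kills $N_i(X,\cL^m)$.
Since $u-m$ is nilpotent, $N_i(X,\cL^m)[1/m]=0$.

Fix a prime $\ell$, and let $\mathcal A$ be the colimit of the algebras
$\Sym(\cL^{1+j\ell a})$, $j\ge0$, along multiplication by $s^\ell$. Put
$X'=\Spec\mathcal A$. By continuity of $K$-theory \cite[7.2]{TT}, the
kernel of $K_i(X')\to K_i(X)$ vanishes after localization at $\ell$.

The map $X'\to X$ is flat. It is an isomorphism over the zero scheme $Z$
of $s$, and over $U$ it is $\bbL|_U\to U$. Excision gives
$K(X\on Z)\simeq K(X'\on Z)$, so the localization sequence identifies
the above kernel with $N_i(U,\cL|_U)$; see \cite[7.1, 7.4]{TT}. As
$\ell$ is arbitrary, this group is zero.
\end{proof}

\begin{cor}\label{stalks}
If $\cL$ is ample and $N_i(X,\cL)=0$, then $NK_i(\cO_{X,x})=0$ for every
$x\in X$.
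\end{cor}

\begin{proof}
The affine open sets $X_s$ on which $\cL$ is trivial form a basis of
neighborhoods of $x$. Apply Proposition~\ref{localize} and pass to the
colimit.
\end{proof}

\section{$NK$ and $cdh$ descent}\label{sec:cdh}

Let $(R,\fm)$ be a noetherian local ring, $X=\Spec R$ and
$U=X-\{\fm\}$. We write $E_\cdh$ for the $cdh$ sheafification of a
presheaf of spectra $E$ on (affine) $X$-schemes of finite type. We use
two facts; see \cite[\S2.1 and Thm.\,B]{EHIK}.
\begin{enumerate}
\item The $cdh$ sheaves are the presheaves which send the empty scheme
to zero, and Nisnevich and abstract blow-up squares to cartesian
squares. So $E\mapsto E_\cdh(Y)$ commutes with all colimits, for each
$Y$.
\item Equivalences of $cdh$ sheaves are detected on stalks. If $E$
commutes with filtered colimits of rings, its stalks are its values on
henselian valuation rings.
\end{enumerate}
Let $F_E$ be the total fiber of the square formed by $E\to E_\cdh$ on
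$X$ and on $U$, and put $F=F_{HH}$. There is an $R$-linear map
$F\to HH(R)$.

\begin{lem}\label{torsion}
Every element of $\pi_*F$ is killed by a power of $\fm$. For a system of
parameters $x$ there is a fiber sequence
\[
F\oo\Kos(x)\to HH(R)\oo\Kos(x)\to HH_\cdh(R)\oo\Kos(x).
\]
\end{lem}

\begin{proof}
For $f\in R$ we have $HH(S)[1/f]=HH(S[1/f])$. The same holds for
$HH_\cdh$ by (1) and (2), because a nonzero localization of a henselian
valuation ring is again one. Hence $F[1/f]=0$ for $f\in\fm$. The values
of $HH$ and $HH_\cdh$ on $U$ are finite limits of modules over rings
$R[1/x_j]$, so they become zero when tensored with $\Kos(x)$.
\end{proof}

In characteristic~0, the next result follows from the formula for $NK$
in \cite{CHWW}. The argument in residue characteristic $p$ is modelled
on the Verschiebung sequence for topological Cartier modules
\cite{AN,McC}.

\begin{prop}\label{connected}
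If $NK(R\on\fm)$ is $n$-connected, then $F$ is $(n-1)$-connected.
\end{prop}

\begin{proof}
Since $NK$ vanishes on valuation rings \cite{KM,KST}, we have
$NK_\cdh=0$ and $F_{NK}=NK(R\on\fm)$. The fibers of $K\to TC$ and of
$K\oo\Q\to HC^-(-\oo\Q)$ are $cdh$ sheaves \cite[Appendix~A]{LT}.
Therefore $F_{NK}\simeq F_{NTC}$. Moreover,
$NHC^-\simeq\bigoplus_{m\ge1}\Sigma HH$ on $\Q$-algebras, so
\[
F_{NK}\oo\Q\simeq\bigoplus\nolimits_{m\ge1}\Sigma F\oo\Q.
\]
This settles the case $\Q\subset R$.

Suppose that the residue characteristic is $p>0$. Then $F[1/p]=0$, so
$\pi_*F_{NK}$ is torsion. Writing $E/p^\infty$ for the cofiber of
$E\to E[1/p]$, we see that $F_{NTC}/p^\infty$ is $(n+1)$-connected.

Let $\bbT$ be the circle group, and let $B_m$ be the space of loops
$z\mapsto wz^m$ in $\bbT$, where $w\in\bbT$. Then
\[
NTHH=THH\oo\Sigma^\infty_+\coprod\nolimits_{m\ge1}B_m,
\]
and the Frobenius of the second factor is induced by precomposition with
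$z\mapsto z^p$; see \cite[IV.3]{NS}. Put $B=\coprod_{j\ge0}B_{p^j}$.
Then $\Psi=TC(THH\oo\Sigma^\infty_+B)/p^\infty$ is a direct summand of
$NTC/p^\infty$.

The group $C_p$ acts freely on $B$ by multiplying $w$, and this action
commutes with the cyclotomic structure. Postcomposition with the $p$th
power map identifies $B/C_p$ with $B-B_1$. Now $TC/p$, and hence
$TC/p^\infty$, commutes with colimits of uniformly bounded below
cyclotomic spectra \cite[2.7]{CMM}. Also $B_1$ is a free $\bbT$-orbit,
so $TC(THH\oo\Sigma^\infty_+B_1)/p^\infty=\Sigma THH/p^\infty$. We
obtain a cofiber sequence of presheaves
\[
\Psi_{hC_p}\to\Psi\to\Sigma THH/p^\infty.
\]
By (1), $\Sigma F_{THH}/p^\infty$ is the cofiber of
$(F_\Psi)_{hC_p}\to F_\Psi$, so it is $(n+1)$-connected. By (1) again,
$F=F_{THH}\oo_{THH(\Z)}\Z$. Hence $\Sigma F/p^\infty\simeq\Sigma^2F$ is
$(n+1)$-connected.
\end{proof}

\section{Filtered Hochschild homology}\label{sec:fil}

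For an ideal $J$ in a ring $S$, let $\cR=\bigoplus_{m\in\Z}J^m$ be the
extended Rees algebra, with $J^m=S$ for $m\le0$. We call $m$ the
\emph{weight}, and write $s$ for the element $1$ in weight $-1$. Let
$\Fil^m(S,J)$ be the weight $m$ part of $HH(\cR/\Z[s])$. Setting $s=1$
gives maps $\Fil^m(S,J)\to HH(S)$, which are compatible with products.
An element $a\in J^m$ gives classes $a$ and $da$ of weight $m$.

\begin{lem}\label{divide}
If $J=tS$ for a nonzerodivisor $t$, then multiplication by $t$ is an
equivalence $\Fil^m(S,J)\to\Fil^{m+1}(S,J)$ for $m\ge1$.
\end{lem}

\begin{proof}
Write $u$ for $t$ in weight $1$. Then $\cR=S[s,u]/(su-t)$ is obtained
from $S$ by the flat base change $\Z[t]\to\Z[s,u]$, $t\mapsto su$. Thus
\[
HH(\cR/\Z[s])=HH(S)\oo_{HH(\Z[t])}HH(\Z[s,u]/\Z[s]).
\]
On the last factor, the cone of $u$ has homology $\Z[s]\oplus\Z[s]\,du$,
which lies in weights $\le1$.
\end{proof}

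Now let $S$ be an algebra over the local ring $R$, take $J=\fm S$, and
let $x_1,\dots,x_r\in\fm$. Give the $x_j$ weight $1$, and let $C^m(x;S)$
be the weight $m$ part of $HH(\cR/\Z[s])\oo\Kos(x)$. It is built from
the $\Fil^{m-j}(S,\fm S)$ with $0\le j\le r$. It commutes with filtered
colimits in $S$, and it maps to $HH(S)\oo\Kos(x)$.

\begin{lem}\label{skoda}
Let $O$ be a valuation ring over $R$ with $(x_1,\dots,x_r)O=\fm O$. Then
$C^m(x;O)=0$ for $m>r$. Consequently, if $(x)$ is a reduction of $\fm$,
then $C^m(x;-)_\cdh=0$ for $m>r$.
\end{lem}

\begin{proof}
If $\fm O=0$, then $\Fil^j(O,\fm O)=0$ for $j\ge1$. Otherwise some $x_j$
is a nonzero generator of $\fm O$, and Lemma~\ref{divide} applies.
\end{proof}

We will show that no ring satisfies the following hypothesis. We assume
it from here until the end of the proof of Proposition~\ref{none}.

\begin{hyp}\label{H}
$(R,\fm)$ is a complete noetherian local ring of dimension $d\ge1$ and
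positive depth. Its residue field $k$ is separably closed, of
characteristic $p\ge0$. The spectrum $NK(R\on\fm)$ is $(d+1)$-connected,
and $R$ is not regular.
\end{hyp}

We put
\[
V=\fm/\fm^2,\quad V'=\fm/(p,\fm^2),\quad
e=\dim V,\quad e'=\dim V',\quad c=e-d\ge1.
\]
Thus $e'=e$ if $p\in\fm^2$, and $e'=e-1$ otherwise. We fix a coefficient
field of $R/(p,\fm^2)$, so that this ring is $k\oplus V'$. Since $k$ is
infinite, $d$ general elements of $\fm$ generate a reduction of $\fm$.

By Proposition~\ref{connected}, $F$ is $d$-connected. So for every
system of parameters $x$,
\begin{equation}\label{iso}
\pi_i\bigl(HH(R)\oo\Kos(x)\bigr)\cong
\pi_i\bigl(HH_\cdh(R)\oo\Kos(x)\bigr),\qquad i\le d.
\end{equation}

\begin{cor}\label{vanish}
Let $(x_1,\dots,x_d)$ be a reduction of $\fm$. Let
$\zeta\in HH_i(R,R/(x))$ come from $\pi_iC^m(x;R)$, with $m>d$.
\begin{enumerate}
\item If $i\le d$, then $\zeta=0$.
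\item If $i=d+1$, then $\zeta$ is the image of an element of
$HH_{d+1}(R)$ which is killed by a power of $\fm$.
\end{enumerate}
In particular, $v_0\,dv_1\cdots dv_d=0$ in $HH_d(R,R/(x))$ for all
$v_0,\dots,v_d\in\fm$.
\end{cor}

\begin{proof}
By Lemmas~\ref{torsion} and~\ref{skoda}, $\zeta$ comes from
$\pi_i(F\oo\Kos(x))$. This group is zero for $i\le d$, and is a quotient
of $\pi_{d+1}F$ for $i=d+1$.
\end{proof}

We have two ways of showing that a class is nonzero. First, let
$D:R\to A$ be a derivation into an $R$-algebra. It defines a contraction
$\iota_D$ on $HH_*(R,A)$, by the formula
\[
a\oo r_1\oo r_2\oo\cdots\mapsto aD(r_1)\oo r_2\oo\cdots
\]
on the Hochschild complex of a flat resolution of $R$. This is an
$A$-linear graded derivation for the shuffle product, and
$\iota_D(dr)=Dr$. Hence
\[
\langle D_1,\dots,D_d\rangle=\iota_{D_d}\cdots\iota_{D_1}:HH_d(R,A)\to A
\]
sends $dv_1\cdots dv_d$ to $\det(D_iv_j)$. It kills
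$\theta\cdot HH_{d-1}(R,A)$ if all the $D_i$ vanish on
$\theta\in\Omega^1_R\oo A$. Second, we have:

\begin{lem}\label{cyclic}
Let $A=k\oplus N$ with $N^2=0$, and let $v_0,\dots,v_d\in N$ be linearly
independent. Then $v_0\,dv_1\cdots dv_d\ne0$ in $HH_d(A/k)$.
\end{lem}

\begin{proof}
Extend the $v_i$ to a basis. Consider the summand of the normalized
Hochschild complex which has degree $1$ in each $v_i$ and degree $0$ in
the other basis elements. Its $d$-chains have as a basis the orderings
of $v_0,\dots,v_d$. The boundaries identify each ordering, up to sign,
with its cyclic rotations. So the orderings which begin with $v_0$ form
a basis of the homology, and our class is their signed sum.
\end{proof}

\section{An upper bound for the multiplicity}\label{sec:upper}

\begin{lem}\label{large}
We have $e'\le2d$.
\end{lem}

\begin{proof}
Let $(x_1,\dots,x_d)$ be a reduction of $\fm$. If $e'>2d$, then
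$R/(p,x,\fm^2)=k\oplus N$ with $\dim N>d$. Then Lemma~\ref{cyclic}
contradicts Corollary~\ref{vanish}.
\end{proof}

Choose generators $y_1,\dots,y_e$ of $\fm$, with $y_e=p$ if
$p\notin\fm^2$. Let $W$ be a Cohen ring of $k$, with $W=k$ if $p=0$, and
choose a surjection $W[[y_1,\dots,y_e]]\to R$. Its kernel is generated
by elements of $(y)^2$ and one further element $p-g$. Here $g=y_e$ if
$p\notin\fm^2$, and $g\in(y)^2$ otherwise; we take $g=0$ if $p=0$.

The ring $P=W[[y]]/(p-g)$ is regular local of dimension $e$. If $\fn$ is
its maximal ideal, then $R=P/I$ with $I\subset\fn^2$. Let
$I_2\subset\Sym^2V$ be the space of quadratic parts of elements of $I$.

\begin{lem}\label{derivations}
Let $k'$ be an extension of $k$, and $\lambda:V\to k'$ a nonzero linear
map. There is a local $R$-algebra $A_\lambda$ of length $2$, with
residue field $k'$ and maximal ideal $(\epsilon)$, in which each
$v\in\fm$ becomes $\lambda(v)\epsilon$.

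If the differentials at $\lambda$ of the quadrics in $I_2$ span a space
of dimension $\le e-1-r$, then there are derivations
$D_1,\dots,D_r:R\to A_\lambda$ and elements $v_1,\dots,v_r\in\fm$ such
that $\det(D_iv_j)$ is a unit.
\end{lem}

\begin{proof}
Map $W$ to a Cohen ring $W'$ of $k'$, and put
$A_\lambda=W'[\epsilon]/(\epsilon^2,p-\lambda(p)\epsilon)$. Here we use
a lift of $\lambda(p)$ to $W'$, taken to be $0$ if $\lambda(p)=0$. Send
$y_b$ to $\lambda(y_b)\epsilon$.

For $\mu\in (k')^e$, choose a lift to $A_\lambda^e$ and consider the
derivation $\sum\mu_b\,\partial/\partial y_b$ from $W[[y]]$ to
$A_\lambda$. It sends an element of $(y)^2$ with quadratic part $q$ to
$dq_\lambda(\mu)\epsilon$. Killing $p-g$ imposes one more linear
condition on $\mu$; if $g=y_e$, we lift $\mu_e=0$ to $0$. So the $\mu$
in a space of dimension at least $r$ give derivations of $R$.
\end{proof}

\begin{lem}\label{quadrics}
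The affine cone defined by $I_2$ has dimension $d$.
\end{lem}

\begin{proof}
It contains the tangent cone of $R$. Suppose that, over an algebraic
closure $k'$ of $k$, it has a component of dimension $>d$. Let
$(x_1,\dots,x_d)$ be a reduction of $\fm$. The component contains a
point $\lambda\ne0$ at which all the $x_j$ vanish, and the tangent space
at $\lambda$ has dimension $>d$. So Lemma~\ref{derivations} applies with
$r=d$, and $A_\lambda$ is an $R/(x)$-algebra. Choose $v_0\in\fm$ with
$\lambda(v_0)\ne0$. Then $\langle D_1,\dots,D_d\rangle$ is nonzero on
$v_0\,dv_1\cdots dv_d$, contrary to Corollary~\ref{vanish}.
\end{proof}

\begin{lem}\label{ci}
Let $x_1,\dots,x_d,z_1,\dots,z_c$ generate $\fn$, and put $\bar P=P/(x)$
and $A=R/(x)$. Suppose that $A=\bar P/(f_1,\dots,f_c)$, where the
$f_a\in I$ have quadratic parts which, modulo $(x)$, form a regular
sequence in $k[z]$. Then for each $j\ge0$ there is a class
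$\zeta_j\in\pi_{2j}C^{2j+c}(x;R)$ with nonzero image in
$HH_{2j}(A/\bar P)$.
\end{lem}

\begin{proof}
Write each $f_a$ as a quadratic form in $x,z$ with coefficients in $P$,
and replace the coefficients by indeterminates $r$. Let $B$ be the
localization of $\Z[r]$ at the preimage of $\fn$. Put $Q=B[x,z]/(f)$ and
$\bar Q=Q/(x)$, with $B$ in weight $0$ and $x,z$ in weight $1$. There is
a graded map from $Q$ to the extended Rees algebra of $(R,\fm)$. The
sequence $(f,x)$ is regular, and $\bar Q$ vanishes in weights $>c$,
because both statements hold over the residue field of $B$.

The Hochschild--Kostant--Rosenberg filtration of $HH(Q)$ is complete.
Its graded pieces are the shifted derived exterior powers of the
cotangent complex. So the associated graded of
$HH(Q)\oo\Kos(x)=HH(Q,\bar Q)$ is
\[
\bar Q\oo\Lambda^*(dr,dx,dz)\oo\Gamma^*(\xi_1,\dots,\xi_c),
\qquad \xi_a\mapsto df_a,
\]
where $\xi_a$ has degree $2$ and weight $2$. In degree $i$ it has
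weights $\le i+c$.

Modulo $(x)$, write $f_a=\sum_b\ell_{ab}z_b$ with $\ell_{ab}$ linear,
and let $\Delta=\det(\ell_{ab})$. Then $z_b\Delta=0$ in $\bar Q$, and
the coefficients of $df_a$ lie in $(z)\bar Q$. Hence
$\Delta\gamma_j(\xi_1)$ is a cycle of degree $2j$ and weight $2j+c$.
There is nothing of this weight in degree $2j-1$, so the cycle lifts to
a class in $HH_{2j}(Q,\bar Q)$. Let $\zeta_j$ be its image.

Finally, $HH_{2j}(A/\bar P)=\Gamma^j_A(A\xi_1\oplus\dots\oplus A\xi_c)$.
By naturality of the filtration, $\zeta_j$ maps to
$\Delta\gamma_j(\xi_1)$ in this group. This is nonzero because $\Delta$
generates the socle of $A$.
\end{proof}

In the situation of Lemma~\ref{ci}, the ideal $(x)$ is a reduction of
$\fm$, since the associated graded ring of $R$ has finite length modulo
$(x)$.

\begin{prop}\label{upper}
We have $c\ge2$ and $\mult(R)\le2^c-1$.
\end{prop}

\begin{proof}
Choose $x_1,\dots,x_d$ general. By Lemma~\ref{quadrics}, $I_2$ contains
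$c$ quadrics which form a regular sequence modulo $(x)$. So $A=R/(x)$
has length at most $2^c$. Since $\mult(R)$ is at most this length, and
the length is $2$ when $c=1$, it suffices to show that the length is not
$2^c$. Suppose that it is. Then Lemma~\ref{ci} applies.

If $c\ge2$ or $d$ is even, take $j=\lfloor d/2\rfloor$. Then
$2j\le d<2j+c$, and $\zeta_j$ contradicts Corollary~\ref{vanish}(1). We
may therefore assume that $c=1$ and $d=2j+1$.

Suppose first that $\dim I_2<d$. Apply Lemma~\ref{derivations} with
$k'=k$ and with $\lambda$ killing $x$, so that $A_\lambda=A$. We get a
derivation $D:R\to A$ and $v\in\fm$ such that $Dv$ is a unit. The class
$dv\cdot\zeta_j$ has degree $d$ and weight $d+1$, so it is zero in
$HH_d(R,A)$. Applying $\iota_D$ gives
$(Dv)\zeta_j=dv\cdot\iota_D\zeta_j$. This is impossible, since $dv$ maps
to zero in $HH_*(A/\bar P)$ and $\zeta_j$ does not.

Now suppose that $\dim I_2\ge d$. We claim that $x$ can be chosen so
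that Lemma~\ref{ci} still applies and $R_1=R/(x_2,\dots,x_d)$ is a
hypersurface in the two-dimensional regular ring
$P_1=P/(x_2,\dots,x_d)$. If $I$ is principal, then $d=1$ and there is
nothing to do. Otherwise, since $I$ has height $1$, we have $I=fI'$ with
$f\in\fn$ and $I'\subset\fn$. As $\dim I_2\ge d$, we have
$f\notin\fn^2$, and $I'$ contains $d$ elements which are independent
modulo $\fn^2$. They generate $I'$, because $P/I'\cong fR$ has positive
depth. We may name them $w,x_2,\dots,x_d$ in such a way that
$f\notin(x_2,\dots,x_d)+\fn^2$. Then $R_1=P_1/(fw)$, and a general
choice of $x_1$ proves the claim.

By Corollary~\ref{vanish}(2), the image of $\zeta_{j+1}$ in
$HH_{d+1}(R,A)$ comes from an $\fm$-power torsion element of
$HH_{d+1}(R)$. This element maps to zero in
$HH_{d+1}(R_1/P_1)\cong R_1$, which has positive depth. So it maps to
zero in $HH_{d+1}(A/\bar P)$, a contradiction.
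\end{proof}

\section{A lower bound for the multiplicity}\label{sec:lower}

Let $Y$ be the normalization of the blow-up of $\fm$ in $X_\red$, where
$X=\Spec R$. Since $R$ is excellent, $Y$ is projective over $X$. The map
$Y\to X_\red$ is an isomorphism outside a closed set $Z$ of dimension
$<d$ which contains $\fm$. Put $\cO(1)=\fm\cO_Y$. Let $E$ be the reduced
closed fiber of $Y$, and $\cI$ its ideal. The elements of $V$ give
sections of $\cO_E(1)$ which generate it.

Let $E_i$ be the components of $E$ of dimension $d-1$. Write $\delta_i$
for the degree of $\cO(1)$ on $E_i$ over $k$, and $O_i$ for the discrete
valuation ring of $Y$ along $E_i$. If $m_i$ is the valuation of
$\fm O_i$, then the projection formula for the exceptional divisor gives
\begin{equation}\label{degree}
\sum m_i\delta_i=\mult(R_\red)\le\mult(R).
\end{equation}

Let $E^\circ$ be a dense open subset of $\bigcup E_i$ along which $Y$
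and $E$ are regular. We will shrink it as needed before making the
following choices. Choose $x'=(x_2,\dots,x_d)$ general in $\fm$, and let
$\Gamma\subset Y$ be the zero scheme of these sections of $\cO(1)$. Then
$x'$ generates a reduction of $\fm$ on $Z$. Also $\Sigma=\Gamma\cap E$
is a finite subset of $E^\circ$ which meets every $E_i$. Hence $\Gamma$
is finite over $X$, and every open set containing $\Sigma$ contains
$\Gamma$. Moreover $\Gamma-\Sigma$ lies over $X-Z$.

Let $T$ be the semilocal ring of $Y$ at $\Sigma$. Choose $x_1\in\fm$
with $\fm T=x_1T$, and put $u_j=x_j/x_1$ for $2\le j\le d$. Then
$\Gamma=\Spec T/(u)$, and the $k$-algebra $T/(\cI,u)$ has dimension
$\sum\delta_i$. Put
\[
H_*=\pi_*\Fil^1(T,\cI T).
\]
For $\omega\in\pi_*\Fil^d(R,\fm)$, Lemma~\ref{divide} allows us to form
$\omega/x_1^{d-1}\in\pi_*\Fil^1(T,\fm T)$. Let $\omega^\flat$ be its
image in $H_*$.

\begin{prop}\label{gysin}
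For $q\le d$ and $N\ge1$ there are maps
\[
\tau_N:H_q\to HH_q\bigl(R,R/(x_1^N,x')\bigr),
\]
compatible with change of $N$ and with multiplication by $\Omega^*_R$.
They kill $(u)H_q$, and $\tau_N(\omega^\flat)$ is the image of $\omega$.
\end{prop}

\begin{proof}
Let $\cK\subset\Kos(x')\oo\cO_Y$ be the subcomplex with
$\Lambda^j(\cO^{d-1})\oo\cO(d-1-j)$ in degree $j$. It is exact outside
$\Gamma$, and over $T$ it is isomorphic to $\Kos(u)$. On affine
$Y$-schemes $\Spec S$ we have a commutative square of presheaves of
$HH(R)$-modules
\[
\begin{array}{ccc}
\Fil^1(S,\fm S)\oo\cK&\longrightarrow&C^d(x';S)\\
\downarrow&&\downarrow\\
\Fil^1(S,\cI S)\oo\cK&\longrightarrow&M(S)=HH(S)\oo\Kos(x').
\end{array}
\]
The top map is multiplication in the Rees algebra.

Let $\Phi$ be any of the three corners other than $M$. It vanishes on
valuation rings over $E$. It also vanishes on valuation rings over
$Y-\Gamma$, by exactness of $\cK$ or by Lemma~\ref{skoda}. Every
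valuation ring over $Z_Y=Z\times_XY$ is of one of these two kinds, since
$x'$ generates a reduction on $Z$. Hence $\Phi_\cdh(Z_Y)=0$, and
$\Phi_\cdh(Y)\simeq\Phi_\cdh(Y')$ for every open $Y'\supset\Sigma$.
Using the abstract blow-up square for $Y\to X$ and $Z$, we get maps
\begin{align*}
\Phi(T)\to\Phi_\cdh(Y)
&\to\fib\bigl(M_\cdh(Y)\to M_\cdh(Z_Y)\bigr)\\
&\simeq\fib\bigl(M_\cdh(X)\to M_\cdh(Z)\bigr)\to M_\cdh(X),
\end{align*}
which are natural in $\Phi$.

The presheaf $C^d(x';-)$ is defined on $X$-schemes, and its
sheafification vanishes on $Z$. So for this corner, the composite with
$C^d(x';R)\to C^d(x';T)$ is the canonical map to $M_\cdh(X)$. For the
lower left corner we get a map
\[
H_q\to\pi_q\bigl(\Fil^1(T,\cI T)\oo\Kos(u)\bigr)\to\pi_qM_\cdh(X).
\]
It kills $(u)H_q$, and by the square it sends $\omega^\flat$ to the
image of $\omega$. To define $\tau_N$, map $M_\cdh(X)$ to
$HH_\cdh(R)\oo\Kos(x_1^N,x')$ and use \eqref{iso}.
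\end{proof}

The next result says that, along $E_i$, the forms $dy_b$ satisfy as many
relations as they would if $k$ were perfect. This is where we deal with
inseparability.

\begin{prop}\label{relations}
Let $O=O_i$, with uniformizer $\pi$. There is a rank $c$ direct summand
$\cN$ of $O^e$ such that, for every $(a_b)\in\cN$,
\[
\sum a_b\,dy_b\ \in\ \pi O\cdot\Omega^1_R
\quad\text{in }\pi_1\Fil^1(O,\pi O).
\]
Here $dy_b$ and $\pi$ have weight $1$, and $\Omega^1_R$ has weight $0$.
\end{prop}

\begin{proof}
Write $O=\tilde P/\fq$, where $(\tilde P,\fM)$ is a local ring of a
polynomial algebra $P[t_1,\dots,t_r]$. Let $\kappa$ be the residue field
of $O$. Since $O$ is birational to a $d$-dimensional quotient of $P$,
the module $\fq/\fq^2$ is free of rank $c+r$, and the map
$\fq/\fq^2\to O^r$ given by the $\partial/\partial t_j$ is generically
onto. So its kernel is a summand of rank $c$. Let
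$f_1,\dots,f_c\in\fq$ represent a basis of the kernel. As $O$ is
regular, they are independent modulo $\fM^2$.

\emph{Case 1: every $f_a$ lies in $\fn\tilde P+\fM^2$.} Let $f$ be one
of them, and write $f=\sum a_by_b+\sum h_jh'_j$ with $h_j,h'_j\in\fM$.
Put
\[
\omega=\sum\frac{y_b}\pi\,da_b+
\sum\Bigl(\frac{h_j}\pi\,dh'_j+\frac{h'_j}\pi\,dh_j\Bigr)
\in\Omega^1_{\tilde P}\oo O.
\]
Then $\pi\omega=df-\sum a_b\,dy_b$ has no $dt_j$ terms, so
$\omega\in\Omega^1_P\oo O$. Since $f=0$ in $O$, the Leibniz rule gives
$\sum a_b\,dy_b+\pi\omega=0$ in $\pi_1\Fil^1(O,\pi O)$. The $c$ vectors
$(a_b)$ obtained in this way are independent modulo $\pi$, and we let
$\cN$ be their span.

\emph{Case 2: some $f=f_a$ is not in $\fn\tilde P+\fM^2$.} We will
derive a contradiction. The form $\nu=df$ lies in $\Omega^1_P\oo O$ and
vanishes in $\Omega^1_O$. We also write $\nu$ for its image in
$\Omega^1_R\oo O$. Now $f$ is a regular parameter of
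$\tilde P/\fn\tilde P$, a local ring of $k[t]$. Since $\kappa$ is
separable over its prime field, $df\ne0$ in $\Omega^1_{k[t]}\oo\kappa$.
So $\nu$ has nonzero image in $\Omega^1_k\oo\kappa$.

Choose a derivation of $k$ which is nonzero on this image. Lift it to
$W$, and extend it to a derivation $\partial$ of $W[[y]]$ with
$\partial y_b=0$. It induces a derivation $\partial:R\to R/\fm^2$.

Consider the $O$-linear combinations of $\partial$ and the
$\partial/\partial y_b$, as derivations $W[[y]]\to O$. The kernel of
$W[[y]]\to O$ is a prime of height at most $c+1$. So the combinations
which kill it form a direct summand of rank at least
$(e+1)-(c+1)=d$. These are derivations $R\to O$. They extend to the
fraction field of $O$, so they kill $\nu$. Since $\partial(\nu)\ne0$ in
$\kappa$, this summand, reduced modulo $\pi$, projects injectively to
the span of the $\partial/\partial y_b$. After renumbering the $y_b$, we
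therefore have derivations
\[
D_1,\dots,D_d:R\to O,\qquad D_j(\nu)=0,\qquad
D_j(y_l)=\delta_{jl}\quad(1\le j,l\le d).
\]

Shrink $E^\circ$ so that these data are defined along $E_i\cap E^\circ$,
with $\nu=0$ in $\Omega^1_Y$ and $\partial(\nu)$ invertible there. Pick
$z\in\Sigma\cap E_i$. After multiplying $\nu$ by an element of $T$ which
is a unit at $z$, we have $\nu\in\Omega^1_R\oo T$ and $\nu=0$ in
$\Omega^1_T$. Let $B$ be a one-dimensional quotient domain of $T_z/(u)$.
It is finite over $R$, and $x_1$ is a nonzero nonunit of $B$.

Composing $\tau_N$ with $\langle D_1,\dots,D_d\rangle$ and taking the
limit over $N$, we get an $R$-linear map $\psi_0:H_d/(u)H_d\to B$. This
map is $T$-linear. Indeed, $B$ has no $x_1$-torsion, and
$R[1/x_1]\to(T/(u))[1/x_1]$ is onto because $\Gamma-\Sigma$ lies over
$X-Z$. Put $\gamma=(x_1\,dy_2\cdots dy_d)^\flat\in H_{d-1}$. Then
\begin{equation}\label{gamma}
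\psi_0(dy_1\cdot\gamma)=x_1,\qquad \nu\cdot\gamma=0,\qquad
dy_j\cdot\gamma=0\quad(2\le j\le d).
\end{equation}

Put $\bar B=B/x_1^2B$, $S=T\oo_R\bar B$ and $\bar H_*=H_*\oo_R\bar B$.
For $\lambda\in R$, the derivations $D_1+\lambda\partial,D_2,\dots,D_d$
from $R$ to $\bar B$ define, through $\tau_2$, a $\bar B$-linear map
$\psi_\lambda:\bar H_d\to\bar B$. It is an affine-linear function of
$\lambda$, and for $\lambda=0$ it is induced by the map $\psi_0$ above.
Let $\Theta_\lambda\subset\Omega^1_R\oo\bar B$ be the common kernel of
these derivations. Then $\psi_\lambda$ kills the $S$-submodule
$\Theta_\lambda\bar H_{d-1}$ of $\bar H_d$.

In $\Omega^1_R\oo S$ we have
\[
\nu\equiv\sum\nolimits_{j=1}^d a_j(\lambda)\,dy_j
\pmod{S\Theta_\lambda},\qquad
a_1(\lambda)=(D_1+\lambda\partial)(\nu)\in S.
\]
The multiplication $S\to\bar B$ sends $a_1(\lambda)$ to
$\lambda\partial(\nu)$. By \eqref{gamma}, $a_1(\lambda)\,dy_1\cdot\gamma$
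lies in $\Theta_\lambda\bar H_{d-1}$.

Choose units $\lambda,\lambda'$ of $R$ whose difference is a unit, and
put $a=a_1(\lambda)a_1(\lambda')$. Both $\psi_\lambda$ and
$\psi_{\lambda'}$ kill $a\,dy_1\cdot\gamma$, so $\psi_0$ does too. But
$\psi_0$ is $S$-linear and $a$ maps to a unit of $\bar B$. Thus $x_1=0$
in $\bar B$, which is absurd.
\end{proof}

\begin{rem}\label{reduced}
Suppose that $m_i=1$. Setting $s=0$ maps $\pi_1\Fil^1(O,\pi O)$ to
$\Omega^1_{\kappa[\pi]/k}$, where $\kappa[\pi]$ is the associated graded
ring of $O$. This map kills $\pi O\cdot\Omega^1_R$. So the forms $dv$,
$v\in V$, span a $\kappa$-space of dimension $\le d$ in
$\Omega^1_{\kappa[\pi]/k}$. Taking the coefficient of $d\pi$, we also
see that for $(a_b)\in\cN$ the section $\sum a_by_b$ of $\cO(1)$
vanishes on $E_i$.
\end{rem}

Shrink $E^\circ$ so that, for each $z\in E^\circ$, the relations of
Proposition~\ref{relations} hold over $\cO_{Y,z}$ and form a rank $c$
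summand $\cN_z$ of $\cO_{Y,z}^e$. We regard its fiber $\cN(z)$ as a
subspace of $V\oo k(z)$.

Let $\Theta$ be the kernel of the map $\Omega^1_R\to V'$ given by the
derivation $R\to k\oplus V'\to V'$. Thus
$\Omega^1_R=\Theta+\sum R\,dy_b$. Let
\[
G\subset H_d/\bigl((x_1,u)H_d+\Theta H_{d-1}\bigr)
\]
be the $T$-submodule generated by the classes $(dv_1\cdots dv_d)^\flat$
with $v_j\in\fm$. By the Leibniz rule, these classes define a $k$-linear
map $\Lambda^dV\to G$. The module $G$ is the sum of its localizations
$G_z$, $z\in\Sigma$.

\begin{prop}\label{lower}
Let $z\in\Sigma\cap E_i$.
\begin{enumerate}
\item $G_z$ is a quotient of $\Lambda^d(T_z^e/\cN_z)\oo T_z/(\cI,u)$,
which is free of rank one over $T_z/(\cI,u)$.
\item If $v\in V$ vanishes on $E_i$, then $v\wedge\Lambda^{d-1}V$ maps
to zero in $G_z$.
\item The projection $\Lambda^dV\to\Lambda^dV'$ factors through $G$.
\end{enumerate}
Consequently $\binom{e'}{d}\le\dim_kG\le\sum\delta_i$.
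\end{prop}

\begin{proof}
Let $\cI T_z=(\pi)$ and $m=m_i$. We work in the Rees algebra of
$(T_z,\pi T_z)$, giving the elements of $\fm$ weight $m$. Then
$\omega=dv_1\cdots dv_d$ has weight $dm$. By Lemma~\ref{divide},
multiplication by $x_1^{d-1}$ is bijective from weight $1$ to weight
$(d-1)m+1$, and it sends $\omega^\flat$ to $s^{m-1}\omega$.

Every class of weight $dm+1$ is $x_1^d$ times a class of weight $1$.
Hence $\pi\omega^\flat$ is divisible by $x_1$, and so is $\omega^\flat$
if $v_1\in\pi^{m+1}T_z$. This proves (2), and shows that $\cI$ kills
$G_z$.

For $(a_b)\in\cN_z$, the class $s^{m-1}\sum a_b\,dy_b$ lies in
$\pi T_z\cdot\Theta+\sum\pi T_z\,dy_b$. Multiply by $dv_2\cdots dv_d$
and divide by $x_1^{d-1}$. This shows that the surjection
$\Lambda^d(T_z^e)\to G_z$ kills $\cN_z\wedge\Lambda^{d-1}(T_z^e)$, which
proves (1).

A basis of the dual of $V'$ gives derivations $R\to k$ which kill
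$\Theta$. Contracting with $d$ of them at a time defines a map
$HH_d(R,k)\to\Lambda^dV'$. It kills $\Theta\cdot HH_{d-1}(R,k)$, and it
sends $dv_1\cdots dv_d$ to $v_1\wedge\dots\wedge v_d$. Composing it with
$\tau_1$ proves (3).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

\begin{prop}\label{none}
No ring satisfies Hypothesis~\ref{H}.
\end{prop}

\begin{proof}
By Lemma~\ref{large}, Propositions~\ref{upper} and~\ref{lower}, and
\eqref{degree}, we have $e'\le2d$, $c\ge2$ and
\begin{equation}\label{squeeze}
\binom{e'}{d}\le\dim_kG\le\sum\delta_i\le\sum m_i\delta_i\le2^c-1.
\end{equation}
Now $\binom{e'}d=\prod_{j=1}^{e'-d}(d+j)/j$. The first factor is $d+1$,
and every factor is at least $2$. If $e'=e$, the product is at least
$2^c$. So $p\notin\fm^2$ and $e'-d=c-1$. The product is then at least
$(d+1)2^{c-2}$, so $d\le2$. Since $2\le c\le d+1$, three cases remain.

By Lemma~\ref{quadrics}, the quadrics in $I_2$ are not all divisible by
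$p\in V$. Fix $q\in I_2$ with nonzero image $\bar q\in\Sym^2V'$. It
vanishes on the part of $E$ where the section $p$ of $\cO(1)$ vanishes.

\smallskip\noindent
\emph{The case $d=1$, $c=2$.} Here $\dim V'=2$ and $E=\Sigma$. We claim
that there are $v,w\in\fm$, forming a basis of $V'$, such that each zero
of $p$ on $E$ is a zero of $v$ or of $w$. This is clear if $p$ has no
zeros on $E$, or if $\bar q$ factors. Otherwise, fix any basis $v,w$ of
$V'$. At a zero $E_i$ of $p$, the ratio $v/w$ generates an inseparable
quadratic extension of $k$. By \eqref{squeeze}, this extension is the
whole residue field $\kappa$, and $m_i=1$. Then $dv$ and $dw$ are
independent in $\Omega^1_{\kappa[\pi]/k}$, contrary to
Remark~\ref{reduced}. This proves the claim.

Consider $(v\,dw)^\flat\in H_1$. At a point where $p$ generates
$\fm T_z$, it is divisible by $p$. At any other point, $v\,dw$ comes
from $\pi$-adic weight $2m_i+1$, so it is divisible by $x_1^2$. Thus
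$(v\,dw)^\flat\in(p,x_1^2)H_1$. Applying $\tau_2$, we find that
$v\,dw=0$ in $HH_1((k\oplus V')/k)$. This contradicts
Lemma~\ref{cyclic}.

\smallskip\noindent
\emph{The case $d=2$, $c=2$.} All the terms of \eqref{squeeze} equal
$3$. So every $m_i$ is $1$, and the surjections in
Proposition~\ref{lower}(1) are isomorphisms. Also $G\cong\Lambda^2V'$,
so $p\wedge V$ maps to zero in $G$. It follows that $p\in\cN(z)$ for
each $z\in\Sigma$. By Remark~\ref{reduced}, $p$ vanishes on $\Sigma$.
Since $\Sigma$ is general, $p$ vanishes on every $E_i$.

The curves $E_i$ therefore map to the projective plane with coordinates
$V'$. Their image is a cycle of degree $3$ supported on the conic
$\bar q=0$. So $\bar q$ factors over $k$, and some line $v=0$ occurs in
this cycle with multiplicity at least $2$. By
Proposition~\ref{lower}(2), the image of $v\wedge V$ in $G$ has
dimension at most $1$. But its image in $\Lambda^2V'$ has dimension $2$,
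a contradiction.

\smallskip\noindent
\emph{The case $d=2$, $c=3$.} The $\cN(z)$, $z\in E^\circ$, form a
one-parameter family of $3$-dimensional subspaces of a $5$-dimensional
space. So we may assume that $x_2$ lies in none of them. Put
$A=R/(p,x_2,\fm^2)=k\oplus N$, where $\dim N=3$. For each $z\in\Sigma$,
the image of $\cN(z)$ in $N\oo k(z)$ has dimension at least $2$. Choose
$v_0,v_1,v_2\in\fm$, forming a basis of $N$, such that none of these
images lies in the span of $v_1$ and $v_2$.

Let $\Theta'$ be the kernel of $\Omega^1_R\to\Omega^1_{A/k}$. Read the
relations of Proposition~\ref{relations} in $\Omega^1_{T_z}$, express
them in terms of $dv_0,dv_1,dv_2$ modulo $T_z\Theta'$, and eliminate
$dv_0$. We get
\[
a_1\,dv_1+a_2\,dv_2\in T_z\Theta',
\]
where $a_1$ or $a_2$ is a unit of $T_z$. Multiply by $(v_0\,dv_2)^\flat$
or by $(v_0\,dv_1)^\flat$, respectively. As this works at every
$z\in\Sigma$, we see that $(v_0\,dv_1\,dv_2)^\flat\in\Theta'H_1$.
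Applying $\tau_2$, we find that $v_0\,dv_1\,dv_2=0$ in $HH_2(A/k)$. This
contradicts Lemma~\ref{cyclic}.
\end{proof}

\begin{thm}\label{local}
Let $R$ be a noetherian local ring of dimension $d$. If $NK_i(R)=0$ for
all $i\le d+1$, then $R$ is regular.
\end{thm}

\begin{proof}
A nonzero nilpotent $a$ would give a nontrivial class $1+at$ in
$NK_1(R)$. So $R$ is reduced, which settles the case $d=0$. We proceed
by induction on $d$.

By van der Kallen's base change theorem \cite[3.2]{vdK}, the vanishing
of $NK_i$ passes from the reduced noetherian ring $R$ to its \'etale
algebras. We may therefore replace $R$ by its strict henselization. By
Corollary~\ref{stalks} and induction, the punctured spectrum $U$ is
regular, so $NK(U)=0$. Localization and excision \cite[7.1, 7.4]{TT}
give
\[
NK(R)\simeq NK(R\on\fm)\simeq NK(\hat R\on\fm).
\]
The completion $\hat R$ has positive depth, because $R$ does. If $R$
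were not regular, then $\hat R$ would satisfy Hypothesis~\ref{H},
contrary to Proposition~\ref{none}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Corollary~\ref{stalks}, $NK_i(\cO_{X,x})=0$ for all $x\in X$ and
$i\le n$. By Theorem~\ref{local}, $\cO_{X,x}$ is regular if its
dimension is less than $n$. The remaining implication is the homotopy
invariance of $K$-theory for regular schemes.
\end{proof}

\section{Two variants}\label{sec:var}

Ampleness was used only to produce affine open sets of the form $X_s$.
So the criterion gives information for other invertible sheaves as well.

\begin{variant}
Let $\cL$ be any invertible sheaf on a noetherian scheme $X$, and
suppose that $K_i(X)\to K_i(\bbL)$ is an isomorphism for $i\le n$. If
$s$ is a section of a positive power of $\cL$ and $X_s$ is affine, then
$X_s$ is regular in codimension $<n$.
\end{variant}

\begin{proof}
By Proposition~\ref{localize}, the hypothesis passes to $X_s$. There
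$\cL$ is ample, so Theorem~\ref{main} applies.
\end{proof}

We may also allow bundles of higher rank. Recall that a locally free
sheaf $\mathcal E$ of positive rank is called ample if $\cO(1)$ is ample
on $\mathbb P(\mathcal E)$.

\begin{variant}
Let $\mathcal E$ be an ample locally free sheaf on a noetherian scheme
$X$, and put $\mathbb V=\Spec(\Sym\mathcal E)$. If
$K_i(X)\to K_i(\mathbb V)$ is an isomorphism for $i\le n$, then $X$ is
regular in codimension $<n$.
\end{variant}

\begin{proof}
The blow-up of $\mathbb V$ along its zero section is the line bundle
$\Spec(\Sym\cO(1))$ over $\mathbb P(\mathcal E)$. By Thomason's formula
\cite{Th}, $K$-theory sends the blow-up square of a regular immersion to
a cartesian square. So the kernel of $K_i(\mathbb V)\to K_i(X)$ is
$N_i(\mathbb P(\mathcal E),\cO(1))$. By Theorem~\ref{main},
$\mathbb P(\mathcal E)$ is regular in codimension $<n$. Its local ring
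at the generic point of the fiber over $x$ is faithfully flat over
$\cO_{X,x}$ and has the same dimension. The result follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AN} B. Antieau and T. Nikolaus,
\emph{Cartier modules and cyclotomic spectra},
J. Amer. Math. Soc. 34 (2021).

\bibitem{CMM} D. Clausen, A. Mathew and M. Morrow,
\emph{$K$-theory and topological cyclic homology of henselian pairs},
J. Amer. Math. Soc. 34 (2021).

\bibitem{CHWW} G. Corti\~nas, C. Haesemeyer, M. Walker and C. Weibel,
\emph{Bass' $NK$ groups and $cdh$-fibrant Hochschild homology},
Invent. Math. 181 (2010).

\bibitem{CHW} G. Corti\~nas, C. Haesemeyer and C. Weibel,
\emph{$K$-regularity, $cdh$-fibrant Hochschild homology, and a
conjecture of Vorst}, J. Amer. Math. Soc. 21 (2008).

\bibitem{EHIK} E. Elmanto, M. Hoyois, R. Iwasa and S. Kelly,
\emph{Cdh descent, cdarc descent, and Milnor excision},
Math. Ann. 379 (2021).

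\bibitem{GH} T. Geisser and L. Hesselholt,
\emph{On a conjecture of Vorst}, Math. Z. 270 (2012).

\bibitem{HW} C. Haesemeyer and C. Weibel,
\emph{$K$-theory of line bundles and smooth varieties},
arXiv:1707.01192.

\bibitem{HW2} C. Haesemeyer and C. Weibel,
\emph{$K_2$-regularity and normality}, arXiv:2501.01567.

\bibitem{vdK} W. van der Kallen,
\emph{Descent for the $K$-theory of polynomial rings},
Math. Z. 191 (1986).

\bibitem{KM} S. Kelly and M. Morrow,
\emph{$K$-theory of valuation rings}, Compos. Math. 157 (2021).

\bibitem{KST} M. Kerz, F. Strunk and G. Tamme,
\emph{Towards Vorst's conjecture in positive characteristic},
Compos. Math. 157 (2021).

\bibitem{LT} M. Land and G. Tamme,
\emph{On the $K$-theory of pullbacks}, Ann. of Math. 190 (2019).

\bibitem{MMRS} L. Ma, P. M. McDonald, Rebecca R.G. and K. Schwede,
\emph{The Brian\c con--Skoda theorem for pseudo-rational and Du Bois
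singularities and uniformity in excellent rings}, arXiv:2510.11540.

\bibitem{McC} J. McCandless,
\emph{On curves in $K$-theory and $TR$}, arXiv:2102.08281.

\bibitem{NS} T. Nikolaus and P. Scholze,
\emph{On topological cyclic homology}, Acta Math. 221 (2018).

\bibitem{Park} S. G. Park,
\emph{Upper bound on the multiplicity of rational and Du Bois
singularities}, arXiv:2509.21807.

\bibitem{Shen} W. Shen,
\emph{On higher Du Bois singularities and $K$-regularity},
arXiv:2504.12402.

\bibitem{Th} R. W. Thomason,
\emph{Les $K$-groupes d'un sch\'ema \'eclat\'e et une formule
d'intersection exc\'edentaire}, Invent. Math. 112 (1993).

\bibitem{TT} R. W. Thomason and T. Trobaugh,
\emph{Higher algebraic $K$-theory of schemes and of derived categories},
The Grothendieck Festschrift III, Birkh\"auser, 1990.

\bibitem{Vorst} T. Vorst,
\emph{Localization of the $K$-theory of polynomial extensions},
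Math. Ann. 244 (1979).

\end{thebibliography}

\end{document}
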